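\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathcal P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\hR}{\widehat R}
\newcommand{\hE}{\widehat E}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\CF}{\operatorname{CF}}

\begin{document}

\title[Perfect Maps and Quadratic Growth]{Perfect Hamiltonian Diffeomorphisms and Quadratic Growth of Periodic Orbits}
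\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a Hamiltonian diffeomorphism of a closed monotone symplectic manifold has infinitely many periodic orbits as soon as it has one homologically non-trivial periodic point which is not fixed. No condition is imposed on the quantum homology of the manifold. For strongly non-degenerate maps we obtain a dichotomy: either every periodic point is a fixed point, or the number of periodic orbits of period at most $L$ is bounded from below by a constant times $L^2/\log L$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Following Ginzburg and Kerman \cite{GK}, call a Hamiltonian diffeomorphism \emph{perfect} if it has finitely many periodic points and all of them are fixed. Generic elements of Hamiltonian torus actions with isolated fixed points are of this kind. In this paper we prove that a strongly non-degenerate Hamiltonian diffeomorphism of a closed monotone manifold is either perfect or has, up to a logarithm, quadratically many periodic orbits. Without non-degeneracy, one homologically non-trivial periodic point of period at least two forces infinitely many periodic orbits.

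On $S^2$ the second statement follows from Franks' theorem \cite{Fr}; see also \cite{LC}. Its expected generalization, the Hofer--Zehnder conjecture \cite[p.~263]{HZ}, says in its broad form that any periodic orbit beyond those required by homology forces infinitely many. In higher dimensions the results on contractible orbits known to us depend on the ambient manifold. Shelukhin \cite{Sh} proved the conjecture for monotone manifolds with semisimple even quantum homology; see \cite{AL,BX1,CGG} for extensions and another approach. The theorem of Ginzburg and G\"urel on hyperbolic orbits \cite{GG2} also requires a relation in quantum homology. Our theorem applies to all closed monotone manifolds.

The proofs of the Conley conjecture \cite{SZ,Hi,Gi} and of the Hofer--Zehnder conjecture yield, at best, of the order of $L/\log L$ orbits of period at most $L$; see the survey \cite{GG3}. It is asked in \cite{OP} whether, on any closed symplectic manifold, the number $\CN(L)$ of such orbits is either bounded or satisfies $\liminf \log\CN(L)/\log L\geq 2$. We give a positive answer for the contractible orbits of strongly non-degenerate maps on monotone manifolds.

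As in \cite{Sh}, the proof plays an upper bound on the lengths of bars in Floer homology against the Smith theory of \cite{Se,ShZ,Sh}. In \cite{Sh} the upper bound comes from semisimplicity. Ours comes from the rotation of loops, which acts on the Floer complex of $\varphi^k$. We show that this action is homotopic to the identity with an action shift \emph{independent of $k$}. Hence the part of the complex on which the rotation is non-trivial has uniformly short bars, whatever the manifold. A periodic point which is not fixed contributes to exactly this part.

The action of the rotation on filtered Floer homology and its eigenspaces were introduced by Polterovich and Shelukhin \cite{PS}. Our homotopy moves one period at a time, in the spirit of Bangert and Klingenberg \cite{BK}. For non-contractible orbits, results of the same flavor are due to G\"urel \cite{Gu} and Sugimoto \cite{Su}.

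\subsection{Periodic points which are not fixed}
Let $(M^{2n},\omega)$ be a closed \emph{monotone} symplectic manifold, i.e., $[\omega]=\lambda c_1(TM)$ on $\pi_2(M)$ for some $\lambda>0$. This includes symplectically aspherical manifolds. Let $\varphi$ be the time-one map of a Hamiltonian $H\colon\R/\Z\times M\to\R$. We write $H^{(k)}$ for $H$ viewed as a $k$-periodic Hamiltonian, and $\PP_k$ for the set of its contractible $k$-periodic orbits $x\colon\R/k\Z\to M$. The shift
$$
(\tau x)(t)=x(t+1)
$$
generates an action of $\Z/k$ on $\PP_k$, which on initial conditions is the action of~$\varphi$.

As in \cite{GK}, only contractible orbits are considered. Thus a \emph{periodic point} is a point $x(0)$ with $x\in\PP_k$ for some $k$, and its \emph{period} is its minimal period under $\varphi$. Let $\CN(L)$ be the number of $\varphi$-orbits of periodic points of period at most $L$. The map $\varphi$ is \emph{strongly non-degenerate} if all orbits in all $\PP_k$ are non-degenerate.

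An isolated orbit $x\in\PP_k$ has local Floer homology $\HF(x;\F)$ over any field $\F$; see \cite{GG1}. We call $x$ \emph{homologically non-trivial} if $\HF(x;\Q)\neq0$. By the universal coefficient theorem, we then have $\HF(x;\F_p)\neq 0$ for every prime $p$. Non-degenerate orbits are homologically non-trivial, and so are all isolated orbits with non-zero fixed point index. An orbit $x\in\PP_1$ is \emph{alternating} if $d\varphi_{x(0)}$ has no eigenvalues $\pm1$ and has an odd number of eigenvalues in $(-1,0)$.

When $\PP_{\ell p}$ is finite, set
$$
m(\ell,p)=\sum_z\dim\HF(z;\F_p),
$$
where $z$ runs over representatives of those $\tau$-orbits in $\PP_{\ell p}$ whose cardinality is divisible by $p$. In the non-degenerate case, $m(\ell,p)$ is simply the number of these $\tau$-orbits.

\begin{Theorem}
\label{thm:main}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed monotone symplectic manifold. Assume that one of the following conditions holds.
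\begin{itemize}
\item[(i)] For some $\ell$, there is an isolated, homologically non-trivial orbit $y\in\PP_\ell$ such that $y(0)$ is not a fixed point of $\varphi$.
\item[(ii)] There is an alternating orbit $x\in\PP_1$. In this case set $\ell=2$.
\end{itemize}
Then $\varphi$ has infinitely many periodic points. More precisely, if $\PP_\ell$ is finite, there is $c>0$ such that, for every sufficiently large prime $p$, either $\PP_{\ell p}$ is infinite or
$$
m(\ell,p)\geq cp .
$$
\end{Theorem}

\begin{Corollary}
\label{cor:dichotomy}
Let $\varphi$ be a strongly non-degenerate Hamiltonian diffeomorphism of a closed monotone symplectic manifold. Then either $\varphi$ is perfect and has no alternating orbits, or there is $c>0$ such that
$$
\CN(L)\geq c\,\frac{L^2}{\log L}\quad\text{for all sufficiently large $L$.}
$$
\end{Corollary}

\begin{proof}
All sets $\PP_k$ are finite. Suppose that (i) or (ii) holds. For every large prime $p\leq L/\ell$ we obtain at least $cp$ orbits whose period divides $\ell p$ and is divisible by $p$. Distinct primes $p>\ell$ give distinct orbits. By Chebyshev's estimates, the sum of these primes is at least a constant times $L^2/\log L$.

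Otherwise, there are no alternating orbits and every periodic point is fixed. By compactness, the one-periodic orbits of $H$, contractible or not, represent finitely many free homotopy classes. Hence there is one $k$ such that all periodic points come from $\PP_k$, and $\varphi$ is perfect.
\end{proof}

In particular, for strongly non-degenerate maps, perfectness is automatic once the number of periodic points is finite. Moreover, the known restrictions on such maps, for instance the resonance relations of \cite{GK}, hold as soon as $\liminf\CN(L)\log L/L^2=0$.

\begin{Example}
Theorem \ref{thm:main} applies to all Fano manifolds with monotone K\"ahler forms and to their products with tori. Among these are many manifolds with non-semisimple quantum homology, such as $\mathbb T^{2k}\times\CP^m$. On any of them, a hyperbolic periodic point forces infinitely many periodic points, unless it is a fixed point with an even number of eigenvalues in $(-1,0)$. No assumption on the other orbits is needed.
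\end{Example}

\begin{Remark}
The exponent $2$ is the natural one: an integrable twist map of $S^2$ has of the order of $L^2$ circles of periodic points of period at most $L$. We do not know whether the logarithm can be removed.
\end{Remark}

\begin{Remark}
Our results have three limitations. First, we do not prove the Hofer--Zehnder conjecture in full. For strongly non-degenerate maps, Corollary \ref{cor:dichotomy} reduces it to the question whether a perfect map can have too many fixed points. Second, for degenerate maps the linear lower bound counts orbits with their homological multiplicities. Third, we assume monotonicity in order to stay within classical Floer theory. We expect the argument to carry over to the frameworks of \cite{AL,BSWX,BX2}, but do not claim this here.
\end{Remark}

\section{Rotation of loops and short bars}

\subsection{Complexes over Novikov rings}
\label{sec:algebra}
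Fix an odd prime $p$ and set $\K=\F_p((u))$. Denote by
$$
R\subset S\subset\hR
$$
the rings of formal sums $\sum c_jT^{a_j}$, where $0\leq a_j\to\infty$, with coefficients $c_j$ in $\F_p$, $\F_p[[u]]$ and $\K$, respectively. The rings $R$ and $\hR$ are valuation rings. The ring $S$ is a local domain with $S/uS=R$. Its maximal ideal $\fm$ is generated by $u$ and the positive powers of $T$.

All complexes are $\Z/2$-graded and free of finite rank, and $\simeq$ stands for chain homotopy. Over a local ring, an invertible entry of the differential allows one to split off a contractible summand of rank two. Hence every complex is homotopy equivalent to a \emph{minimal} one, whose differential vanishes modulo the maximal ideal. The rank of the minimal complex is the dimension of the homology over the residue field.

A complex over $R$ or $\hR$ is a direct sum of rank-one complexes with zero differential and rank-two complexes with differential $T^b$, $b\geq0$. We call the numbers $b$ its \emph{exponents}. They are the valuations of the elementary divisors of the differential, and the positive ones are the lengths of the finite bars; see \cite{UZ,Sh}.

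For a complex $E$ over $S$, set $\hE=E\otimes_S\hR$. Let $E^0$ be the complex over $\F_p[[u]]$ obtained from $E$ by setting all positive powers of $T$ equal to zero. The reduction of $\hE$ modulo the maximal ideal of $\hR$ is then $E^0\otimes\K$.

\begin{Lemma}
\label{lem:algebra}
Let $E$ be a complex over $S$ and let $P\colon E\to E$ be a chain map with $P^2\simeq P$. Assume that, for some $a,b>0$,
\begin{itemize}
\item[(a)] $T^aP\simeq0$ on $E/uE$;
\item[(b)] all positive exponents of $\hE$ are at least $b$;
\item[(c)] $P$ induces a non-zero map on $H(E^0\otimes\K)$.
\end{itemize}
Then $\dim_{\F_p}H(E/\fm E)\geq b/a$.
\end{Lemma}

\begin{proof}
The hypotheses are invariant under homotopy equivalence. So we may assume that $E$ is minimal, of rank $N=\dim H(E/\fm E)$. Lifting the homotopy in (a) to $E$, we obtain
$$
T^aP=dh+hd+uA
$$
for some $S$-linear maps $h$ and $A$. Thus $uA$ is a chain map homotopic to $T^aP$. Since $P^2\simeq P$, we have $(uA)^iP\simeq T^{ai}P$ for all $i\geq0$.

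Let $f(X)=\det(X-uA)$. By the Cayley--Hamilton theorem,
$$
0=f(uA)P\simeq f(T^a)P .
$$
Now $f(T^a)\equiv T^{aN}$ modulo $u$, so the coefficient of $T^{aN}$ in $f(T^a)$ is a non-zero element of $\K$. Therefore $f(T^a)$ divides $T^{aN}$ in $\hR$, and $T^{aN}P\simeq0$ on $\hE$.

Finally, replace $\hE$ by a minimal complex over $\hR$, and transfer $P$ to it. By (b), its differential is divisible by $T^b$. Hence so is the null-homotopic map $T^{aN}P$. If $aN<b$, then $P$ vanishes modulo the maximal ideal of $\hR$, which contradicts (c).
\end{proof}

\subsection{The rotation operator}
Assume in this subsection that $H^{(k)}$ is non-degenerate, and fix a regular $k$-periodic almost complex structure $J_t$. The Floer complex $\CF(H^{(k)})$ is the free $R$-module generated by $\PP_k$. A cylinder from $x$ to $y$ is counted with its sign and with the weight
\begin{equation}
\label{eq:weight}
T^{\CA(\bar x)-\CA(\bar y)} .
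\end{equation}
Here $\CA$ is the action, and the cappings $\bar x$ and $\bar y$ are related by the cylinder. We use the same weights in all other counts of cylinders. The exponents of $\CF(H^{(k)})$ are differences of actions of capped orbits; see \cite{UZ,Sh}.

Since $H$ is one-periodic, the reparametrization $t\mapsto t+1$ identifies the complex defined by $J_{t-1}$ with the one defined by $J_t$. Precomposing this identification with the continuation map from $J_t$ to $J_{t-1}$, we obtain the \emph{rotation operator}
$$
\rho\colon\CF(H^{(k)})\to\CF(H^{(k)});
$$
cf.\ \cite{PS}. It is a chain map over $R$. The map defined in the same way by the reparametrization $t\mapsto t+j$ is homotopic to $\rho^j$.

\begin{Proposition}
\label{prop:rotation}
There is a constant $C>0$, depending only on an upper bound for the $C^1$-norm of $H$, such that
$$
T^C(\rho-1)\simeq0\quad\text{on $\CF(H^{(k)})$}
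$$
for every $k\geq3$ for which $H^{(k)}$ is non-degenerate.
\end{Proposition}

\begin{proof}
We use Floer equations on the cylinder $Z=\R\times\R/k\Z$ in the following general form. A \emph{datum} consists of a complex structure $j$ on $Z$, a one-form $\alpha$ on $Z$ with values in $C^\infty(M)$, and a family of compatible almost complex structures on $M$ parametrized by $Z$. For large $|s|$ these must coincide with the standard structure $j_0$, the form $\alpha_0=H_t\,dt$ and $J_t$. The equation is $(dv-X_\alpha)^{0,1}=0$.

Let $\kappa\,ds\wedge dt$ be the curvature of $\alpha$, and set $\|\alpha\|=\int_Z\max_M|\kappa|\,ds\,dt$. By the energy identity (see, e.g., \cite[Section 8.1]{MS}), every solution running from $x$ to $y$ satisfies
$$
\CA(\bar x)-\CA(\bar y)\geq-\|\alpha\| .
$$
A regular datum defines a chain map over the field of fractions of $R$, and a path of data defines a chain homotopy. If $\|\alpha\|<C$ along the path, then $T^C$ times this homotopy is defined over $R$. The small perturbations needed for transversality do not affect this strict bound. It therefore suffices to join data for $1$ and for $\rho$ by a path along which $\|\alpha\|$ is bounded independently of $k$.

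The identity is given by $(j_0,\alpha_0,J_t)$. To describe $\rho$, fix a smooth function $\sigma\colon\R\to[0,1]$ equal to $0$ for $s\leq0$ and to $1$ for $s\geq1$. Set $\Phi(s,t)=(s,t+\sigma(s))$. Then $\rho$ is given by the pull-back under $\Phi$ of the datum for the continuation map from $J_t$ to $J_{t-1}$. The one-form of this pull-back is
$$
\alpha_1=\Phi^*\alpha_0=H_{t+\sigma(s)}\big(dt+\sigma'(s)\,ds\big).
$$
Both $\alpha_0$ and $\alpha_1$ are flat. Moreover, $\alpha_1=\alpha_0$ outside the strip $0\leq s\leq1$, because $H$ is one-periodic. The spaces of complex structures on $Z$ and of almost complex structures on $M$ in question are connected, and they do not enter $\|\alpha\|$. So it remains to join $\alpha_0$ to $\alpha_1$.

For a smooth function $\chi\colon\R/k\Z\to[0,1]$, consider
$$
\alpha_\chi=(1-\chi(t))\,\alpha_0+\chi(t)\,\alpha_1 .
$$
This form equals $\alpha_0$ outside the strip. Inside the strip, it is flat wherever $\chi$ is locally equal to $0$ or to $1$. Everywhere, its curvature is bounded in terms of $\sigma$ and the $C^1$-norms of $H$ and $\chi$.

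Fix a smooth function $\eta\geq0$ supported in $[-1,1]$ such that $\sum_{i\in\Z}\eta(t-i)=1$. On $\R/k\Z$, consider the functions
$$
\chi_{i,\nu}(t)=\eta(t-1)+\dots+\eta(t-i+1)+\nu\,\eta(t-i),\qquad 1\leq i\leq k,\quad 0\leq\nu\leq1 .
$$
Since $\chi_{i,1}=\chi_{i+1,0}$, they form a path from $\chi_{1,0}=0$ to $\chi_{k,1}=1$. Their $C^1$-norms are bounded independently of $k$, $i$ and $\nu$. Outside $[0,1]\cup[i-1,i+1]$, the function $\chi_{i,\nu}$ is locally equal to $0$ or to $1$. Thus the curvature of $\alpha_{\chi_{i,\nu}}$ is uniformly bounded and is supported in a set of area at most $3$. This proves the proposition.
\end{proof}

\section{Equivariant complexes: the proof of Theorem \ref{thm:main}}

\subsection{The equivariant Floer complex}
\label{sec:equivariant}
Let $k=\ell p$, where $p>\ell$ is an odd prime. The group $\Z/p$ acts on $k$-periodic loops by shifts through multiples of $\ell$. We assume that the orbits in $\PP_k$ fixed by this action are exactly the $p$th iterates of the orbits in $\PP_\ell$.

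We recall the properties of the $\Z/p$-equivariant Floer complex that we need. This complex was constructed by Seidel \cite{Se} for $p=2$, by Shelukhin and Zhao \cite{ShZ} for aspherical manifolds, and by Shelukhin \cite{Sh} for monotone manifolds. We apply it to the $p$th iterate of $H^{(\ell)}$. In (E1)--(E3) the Hamiltonian $H^{(k)}$ is non-degenerate.

\begin{itemize}
\item[(E1)] A generic $\Z/p$-equivariant family of $k$-periodic almost complex structures, parametrized by $S^\infty$, defines a complex
$$
E=\big(\CF(H^{(k)})\otimes_RS\big)\oplus\big(\CF(H^{(k)})\otimes_RS\big)\theta ,
$$
where $\theta$ is odd. Its differential counts solutions of a parametrized Floer equation with the weights \eqref{eq:weight}, and the power of $T$ is the energy of the solution. Modulo $u$, the second summand is a subcomplex, and $E/uE$ is the mapping cone of $1-\zeta$. Here $\zeta$ is the rotation by a generator of $\Z/p$, so that $\zeta\simeq\rho^{\pm\ell}$.

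\item[(E2)] The complexes defined by different families are related by $S$-linear continuation maps. Up to homotopy, these maps are canonical and compatible with composition. Modulo $u$, they preserve the above subcomplex and induce ordinary continuation maps on the subcomplex and on the quotient.

\item[(E3)] The positive exponents of the Tate complex $\hE$ are the numbers $pb$, each taken twice, where $b$ runs over the positive exponents of $\CF(H^{(\ell)})$. This is the equivariant product-isomorphism theorem in the form proved in \cite{Sh}; for aspherical $M$ see also \cite{ShZ}.

\item[(E4)] Let $H$ be possibly degenerate, with $\PP_k$ finite. Fix small disjoint neighborhoods in $\R/k\Z\times M$ of the graphs of the orbits in $\PP_k$. There is $\epsilon>0$ with the following property. For a sufficiently small non-degenerate one-periodic perturbation of $H$, every solution of energy less than $\epsilon$ entering the differentials and continuation maps above stays in one of these neighborhoods.

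The ordinary Floer cylinders near $z\in\PP_k$ form a complex computing $\HF(z;\F_p)$. The parametrized solutions near a $\Z/p$-orbit in $\PP_k$ form a complex over $\F_p[[u]]$, the \emph{local equivariant complex}. For $y\in\PP_\ell$, the local equivariant complex $E(y^p)$ of the iterate $y^p$ satisfies
$$
\dim_\K H\big(E(y^p)\otimes\K\big)=2\dim\HF(y;\F_p).
$$
These are the crossing energy estimate and the local product-isomorphism theorem of \cite{ShZ}; see also \cite{Sh}.
\end{itemize}

We also use two standard local facts.

\begin{itemize}
\item[(L1)] Let $y\in\PP_\ell$ be isolated, and assume that no eigenvalue of $d\varphi^\ell_{y(0)}$ is a primitive $p$th root of unity. Then $\HF(y^p;\F_p)\cong\HF(y;\F_p)$ up to a shift of degree; see \cite{GG1,Sh}.

\item[(L2)] Let $x\in\PP_1$ be alternating, and let $x^k$ be a non-degenerate even iterate. Then the shift $\tau$ reverses the orientation line of $x^k$; see \cite{BM}.
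\end{itemize}

\subsection{Proof of Theorem \ref{thm:main}}
It suffices to prove the quantitative assertion. Indeed, if $\varphi$ has finitely many periodic points, then all $\PP_k$ are finite and $m(\ell,p)=0$ for large $p$. So assume that $\PP_\ell$ is finite.

\subsubsection{The constants}
Let $D_j$ be the set of differences of actions of capped orbits of $H^{(j)}$. When $\PP_j$ is finite, $D_j$ is a finite union of cosets of the discrete group $\langle\omega,\pi_2(M)\rangle$. We fix three constants independent of $p$:
\begin{itemize}
\item $\beta>0$ such that $D_\ell\cap(0,\beta)=\emptyset$;
\item $C$ as in Proposition \ref{prop:rotation}, valid for all Hamiltonians $C^1$-close to $H$;
\item $r$ such that $\sum_{y\in\PP_\ell}\dim\HF(y;\F_p)\leq r$ for all $p$.
\end{itemize}
For $r$ one can take the number of contractible $\ell$-periodic orbits of one small non-degenerate perturbation of $H$.

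Let $p>\ell$ be a large prime such that $\PP_k$ is finite, where $k=\ell p$. The $\ell$-periodic orbits of $H$ represent finitely many free homotopy classes, so for large $p$ none of these classes has order $p$. Hence the assumption of Section \ref{sec:equivariant} holds for $H$ and for its small perturbations. For large $p$, (L1) applies to all orbits in $\PP_\ell$. In case (ii), it follows that $x^k$ is non-degenerate.

\subsubsection{The complex}
If $H^{(k)}$ is non-degenerate, we can work with the complex $E$ from (E1). In general, we perturb $H$ and then restore the original values of the action, as follows.

Fix $\gamma>0$ with $D_k\cap(0,\gamma)=\emptyset$, and then $\delta>0$ with
\begin{equation}
\label{eq:delta}
(2p+2)\delta<\min\{\gamma,\ \epsilon,\ 1,\ p\beta/2\}.
\end{equation}
Let $H'$ be a one-periodic perturbation of $H$ whose $k$th iterate is non-degenerate. We take it so small that (E4) holds and that every contractible $k$- or $\ell$-periodic orbit $z'$ of $H'$ is close to a unique such orbit $z$ of $H$, with
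$$
|\CA_{H'}(\bar z')-\CA_H(\bar z)|<\delta
$$
for corresponding cappings.

In all complexes, maps and homotopies of period $k$ associated with $H'$, replace the weight of a cylinder from $z'$ to $w'$ by $T^{\CA_H(\bar z)-\CA_H(\bar w)}$. This amounts to rescaling each generator by some $T^e$ with $|e|<\delta$, where $e$ is constant along $\tau$-orbits. In particular, all algebraic identities are preserved.

For the solutions appearing in (E1) and (E2), including the homotopies in (E2), the new power of $T$ lies in $D_k$ and differs from the energy by less than $2\delta$. By \eqref{eq:delta}, it is either $0$ or at least $\gamma$. By (E4), it is $0$ exactly for the solutions staying near one orbit of $H$. Thus the rescaled complexes and maps are still defined over $R$ and $S$. From now on $E$ denotes the rescaled equivariant complex. We have shown that
\begin{equation}
\label{eq:local}
\text{$E^0$ is the direct sum of the local equivariant complexes.}
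\end{equation}
The rescaling changes powers of $T$ by less than $1$, so Proposition \ref{prop:rotation} becomes
\begin{equation}
\label{eq:rotation}
T^{C+1}(\rho-1)\simeq0 .
\end{equation}

\subsubsection{The rank}
We claim that
\begin{equation}
\label{eq:rank}
\dim H(E/\fm E)\leq2\big(r+\ell\,m(\ell,p)\big).
\end{equation}
By (E1) and (E4), $E/\fm E$ is the cone of $1-\zeta$ on a complex with homology
$$
V=\bigoplus_{z\in\PP_k}\HF(z;\F_p).
$$
Hence $\dim H(E/\fm E)=2\dim\ker(1-\zeta_*)$. The map $\zeta_*$ sends the summand of $z$ isomorphically onto the summand of $\tau^{\pm\ell}z$. So a vector fixed by $\zeta_*$ is determined by its components at one point of each $\Z/p$-orbit.

By (L1), the one-point $\Z/p$-orbits contribute at most $r$ to the dimension of the kernel. Every other $\Z/p$-orbit lies in a $\tau$-orbit of cardinality divisible by $p$, and such a $\tau$-orbit contains at most $\ell$ of them. Together they contribute at most $\ell\,m(\ell,p)$. This proves \eqref{eq:rank}.

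\subsubsection{The exponents}
Next, we show that
\begin{equation}
\label{eq:exponents}
\text{every positive exponent of $\hE$ is at least $p\beta/2$.}
\end{equation}
Each exponent of $\CF(H'^{(\ell)})$ is within $2\delta$ of an element of $D_\ell$. It is therefore less than $2\delta$ or greater than $\beta-2\delta$. By (E3), before the rescaling each exponent of the Tate complex is less than $2p\delta$ or greater than $p\beta-2p\delta$.

The rescaling conjugates the differential by a diagonal matrix with entries $T^e$, $|e|<\delta$. This changes the valuation of each elementary divisor by at most $2\delta$. Thus each exponent of $\hE$ is less than $(2p+2)\delta$ or greater than $p\beta-(2p+2)\delta$.

On the other hand, the entries of the differential of $\hE$ lie in the local ring $\K+T^\gamma\hR$. Passing to a minimal complex over this ring, we see that every positive exponent of $\hE$ is at least $\gamma$. Now \eqref{eq:exponents} follows from \eqref{eq:delta}.

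\subsubsection{The projector}
The reparametrization $t\mapsto t+p$ preserves $H'$ and commutes with the action of $\Z/p$. It takes an equivariant family of almost complex structures to another such family and identifies the two equivariant complexes. Composing this identification with a continuation map from (E2), we obtain a chain map
$$
g\colon E\to E .
$$
Reparametrizations take continuation maps to continuation maps, and the reparametrization by $\ell p$ is the identity. Hence $g^\ell\simeq1$. Since $\ell$ is invertible in $\F_p$, we can set
$$
P=1-\frac1\ell\sum_{i=0}^{\ell-1}g^i .
$$
Then $P^2\simeq P$ and $(g-1)P\simeq g-1$. We claim that
\begin{equation}
\label{eq:short}
T^{2C+2}P\simeq0\quad\text{on $E/uE$.}
\end{equation}

By (E2), the map $g$ is block triangular on the cone $E/uE$, and both diagonal blocks are homotopic to $\rho^p$. So both diagonal blocks of $P$ are homotopic to $1-\ell^{-1}\sum_i\rho^{pi}$, which is a polynomial in $\rho$ divisible by $\rho-1$. By \eqref{eq:rotation}, the diagonal blocks of $Q=T^{C+1}P$ are null-homotopic.

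Combine these two null-homotopies into a block diagonal map $h$ of the cone. Then $Q'=Q-(dh+hd)$ is strictly triangular, so $(Q')^2=0$. Therefore $T^{2C+2}P\simeq Q^2\simeq0$, which is \eqref{eq:short}.

\subsubsection{Non-vanishing of the projector}
We show that $g$ does not act as the identity on $H(E^0\otimes\K)$. Since $(g-1)P\simeq g-1$, this implies that
\begin{equation}
\label{eq:nonzero}
\text{$P$ induces a non-zero map on $H(E^0\otimes\K)$.}
\end{equation}
By \eqref{eq:local} and (E4), the map induced by $g$ on $E^0$ sends the local complex of the $\Z/p$-orbit of $z$ to the local complex of the $\Z/p$-orbit of $\tau^pz$.

In case (i), we have $\tau y\neq y$. Since $p$ is prime to $\ell$, we also have $\tau^py\neq y$. Thus $g$ sends the summand $H(E(y^p)\otimes\K)$ to a different summand. The former is non-zero by (E4), because $y$ is homologically non-trivial. Hence $g$ is not the identity.

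In case (ii), the orbit $x^k$ is non-degenerate, and its local equivariant complex is free of rank two over $\F_p[[u]]$. By (E4), its homology over $\K$ is two-dimensional, so its differential vanishes. Modulo $u$, the map $g$ acts on this complex by a triangular matrix. The diagonal entries are given by the action of $\tau^p$ on the orientation line of $x^k$, and are equal to $(-1)^p=-1$ by (L2). Again $g$ is not the identity.

\subsubsection{Conclusion}
By \eqref{eq:short}, \eqref{eq:exponents} and \eqref{eq:nonzero}, Lemma \ref{lem:algebra} applies with $a=2C+2$ and $b=p\beta/2$. Together with \eqref{eq:rank}, it gives
$$
r+\ell\,m(\ell,p)\geq\frac{\beta}{8(C+1)}\,p .
$$
The constants $r$, $\ell$, $\beta$ and $C$ do not depend on $p$, and the theorem follows. \qed

\end{document}
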